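\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\Aa}{\mathfrak a}
\newcommand{\Bb}{\mathfrak b}
\newcommand{\Dd}{\mathfrak d}
\newcommand{\Nn}{\mathfrak N}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\GG}{\mathsf G}
\newcommand{\KK}{\mathbf K}
\newcommand{\vv}{\mathbf v}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\hgt}{\operatorname{ht}}
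\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Mass Equidistribution for Cohomological Forms on $GL_2$ with Hecke Operators at One Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a number field and $p$ a prime which splits completely in $F$. We prove mass equidistribution, with a logarithmic rate, for cohomological cusp forms on $GL_2/F$ of large weight which are only assumed to be eigenforms of the Hecke operators above $p$. Over $\Q$ one operator suffices. We need neither the Ramanujan conjecture nor any uniformity in the weights. We also show that the statement is false at the ramified primes of a real quadratic field.
\end{abstract}

\section{Introduction}
\label{intro}

The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} has a well known analogue for holomorphic cusp forms. It asks whether the probability measures $\mu_f = y^k|f|^2dv$ on the modular surface approach the uniform measure as the weight $k$ grows. The powers of a fixed cusp form show that some condition on $f$ is necessary. Holowinsky and Soundararajan \cite{Ho,HS,So} proved that it is enough for $f$ to be an eigenform of every Hecke operator.

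Marshall \cite{Ma} extended their theorem to Hecke eigenforms of cohomological type and full level over a number field $F$. He assumed that $F$ has narrow class number one, that the forms satisfy the Ramanujan bound, and that each component of the weight exceeds a fixed power of the largest one. For totally real $F$, Nelson \cite{Ne} gave a proof without the conditions on the class number and the weight.

In this paper we ask how many Hecke operators are really needed. For Laplace eigenfunctions on a compact congruence surface, Brooks and Lindenstrauss \cite{BL} showed that one is enough. Their proof uses the geodesic flow, which is not available for holomorphic forms, while the method of Holowinsky and Soundararajan uses multiplicativity at all primes. We shall see that one rational prime nevertheless suffices. The simplest form of our result is as follows.

\begin{theorem}
\label{simple}
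Let $F$ be a number field of narrow class number one, and fix a prime $p$ which splits completely in $F$. Let $f$ run through a sequence of cohomological cusp forms of full level, the largest components of whose weights tend to infinity. If each $f$ is an eigenform of the operators $T_\p$ with $\p \mid p$, then $\mu_f$ tends weakly to the uniform probability measure.
\end{theorem}

For instance, the eigenforms of $T_2$ in $S_k(SL(2,\Z))$ equidistribute. This would follow from \cite{HS} if $T_2$ were known to have simple spectrum, as Maeda's conjecture predicts, but we know of no earlier unconditional proof. Our full result, theorem \ref{main}, allows any class number and any fixed level. It also gives a rate, which is at least as good as that of \cite{Ma} whenever the latter applies.

It is natural to hope that any prime $p$ would do. This is false, even for Hilbert modular surfaces.

\begin{theorem}
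\label{scar}
Let $F$ be a real quadratic field and $\p$ a ramified prime. There are a level prime to $\p$, a closed finite union $Z$ of totally geodesic real surfaces in the associated Hilbert modular variety, and holomorphic cusp forms $f_k \neq 0$ of weight $(k,k)$ for all large even $k$, such that $T_\p f_k = 0$ and $\mu_{f_k}(C) \to 0$ for every compact set $C$ disjoint from $Z$.
\end{theorem}

We do not settle the case of unramified primes which are not completely split.

\subsection{Structure of the Paper}

Notation is fixed in section \ref{notation}, and the results are stated in section \ref{results}. Section \ref{outline} explains the method and its relation to earlier work. The $p$-adic half of the proof occupies section \ref{padic}, and the analytic half sections \ref{sieve} and \ref{subconvex}. They are put together in section \ref{conclusion}. Theorem \ref{scar} is proved in section \ref{ramified}, and some local integrals are computed in section \ref{appendix}.

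\section{Definitions and Notation}
\label{notation}

\subsection{Arithmetic Manifolds}

Let $F$ be a number field of degree $n = r_1+2r_2$, with integers $\OO$ and adeles $\A$. Let $G = PGL_2/F$, let $B$ be its upper triangular subgroup, and put
\[
u(x) = \begin{pmatrix} 1 & x \\ 0 & 1\end{pmatrix}, \qquad a(y) = \begin{pmatrix} y & 0 \\ 0 & 1 \end{pmatrix}.
\]
Let $\KK = \prod \KK_v$ be the standard maximal compact subgroup of $G(\A)$. We write $G_\infty^0$ and $K_\infty$ for the identity components of $G(F\otimes\R)$ and $\prod_{v \mid \infty}\KK_v$. Fix an ideal $\Nn$, let $K \subset G(\widehat\OO)$ be the principal congruence subgroup of level $\Nn$, and define
\[
X = G(F)\backslash G(\A), \qquad Y = X/K_\infty K.
\]
We give both spaces their invariant probability measures. The space $Y$ is a finite union of quotients of $\HH_F = (\HH^2)^{r_1}\times(\HH^3)^{r_2}$. It is connected in the situation of theorem \ref{simple}.

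A \emph{test function} is a smooth function $\phi$ on $Y$ which decays rapidly together with its derivatives. We let $\phi^\circ$ be the function obtained by subtracting from $\phi$ its mean on each component of $Y$. By strong approximation, this removes exactly the projection of $\phi$ to the one dimensional representations. Implied constants may depend on $F$, $\Nn$, $\phi$ and the small exponents in our estimates, but not on the weight or the prime $p$.

\subsection{Eisenstein Series}

Put $H(u(x)a(y)\kappa) = |y|_\A$ for $\kappa \in \KK$, and $\hgt(g) = \max_{\gamma \in G(F)} H(\gamma g)$. Recall that $H(g)H(\gamma g) \le 1$ for $\gamma \in G(F) \setminus B(F)$. Fix a smooth function $\omega \ge 0$ which is supported in $[1/2,4]$ and positive on $[1,2]$, and for $T \ge 1$ define
\[
E_T(g) = T^{-1}\sum_{\gamma \in B(F)\backslash G(F)} \omega(TH(\gamma g)).
\]
This is a Mellin integral of the spherical Eisenstein series $E(g,s)$. That series has a constant residue at $s=1$, and is $O(\hgt(g)^{1/2}|s|^{O(1)})$ on the critical line. We scale $\omega$ so that the residue contributes $1$. Shifting the contour, and noting that $E_T(g) = 0$ when $\hgt(g) > 4T$, we obtain
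\begin{equation}
\label{ET}
E_T(g) - 1 \ll \min\big(1, (\hgt(g)/T)^{1/2}\big).
\end{equation}

\subsection{Automorphic Forms}

A \emph{weight} is a tuple $k = (k_v)_{v\mid\infty}$ of positive even integers. Put $Q_v = k_v^{[F_v:\R]}$ for $v \mid \infty$, put $Q_v = 1$ for finite $v$, and let
\[
Q = \prod_v Q_v, \qquad \LL = \log Q, \qquad \|k\| = \max k_v.
\]
Thus $\LL \asymp \log\|k\|$. In the analytic arguments we may assume that $Q$ is large.

Let $\pi_k = \otimes\pi_{k_v}$ be the cohomological representation of weight $k$, normalised as in \cite{Ma}. At a real place it is the discrete series of weight $k_v$, and we let $\vv_v$ be a unit holomorphic vector of that weight. At a complex place it is unitarily induced from $\operatorname{diag}(z,z^{-1}) \mapsto (z/|z|)^{k_v}$, and $\vv_v$ is a unit vector in its lowest $\KK_v$-type, which has dimension $k_v+1$. With $\vv = \otimes \vv_v$, the space of cohomological cusp forms of weight $k$ is
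\[
\Ss_k = \bigoplus_{\pi_\infty \simeq \pi_k} \vv \otimes \pi_{\rm fin}^K \subset L^2(X),
\]
where $\pi$ runs over cuspidal representations. For $0 \ne f \in \Ss_k$, let $\mu_f$ be the pushforward of $|f|^2/\|f\|^2$ to $Y$. It does not depend on the choice of $\vv$, and is the measure studied in \cite{Ma}.

For $\p \nmid \Nn$, let $T_\p$ be $N\p^{-1/2}$ times the adjacency operator on the tree of $G(F_\p)$. The Hecke eigenvalues $\lambda_\pi$ are real, and by \cite{BlB} they satisfy
\begin{equation}
\label{theta}
|\lambda_\pi(\p^j)| \le (j+1)N\p^{j\theta}, \qquad \theta = 7/64.
\end{equation}
By the \emph{Ramanujan case} we mean that the representations $\pi$ under consideration are tempered at all $\p \nmid \Nn$, and we then set $\theta = 0$. This always holds for totally real $F$ \cite{Bl}, and in parallel weight over CM fields \cite{BCGNT}.

\section{Statement of Results}
\label{results}

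For $f \in \Ss_k$ and $p$ coprime to $\Nn$, define
\[
d_p(f) = \dim \C[T_\p : \p \mid p]\,f.
\]
This is the number of joint eigenspaces of the $T_\p$, $\p \mid p$, in which $f$ has a nonzero component. Our main theorem applies to every cusp form, and the case $d_p(f) = 1$ gives theorem \ref{simple}.

\begin{theorem}
\label{main}
There is $\delta = \delta(F) > 0$ with the following property. Let $p$ be a prime which is coprime to $\Nn$ and splits completely in $F$. For every weight $k$, every nonzero $f \in \Ss_k$ and every test function $\phi$,
\[
\mu_f(\phi^\circ) \ll p^n d_p(f) (\log\|k\|)^{-\delta}.
\]
Suppose that the representations which contribute to $f$ satisfy the Ramanujan bound. Then we may take any $\delta < 7/2 - 2\sqrt3 = 0.0358\ldots$ if $\phi$ is a Hecke-Maass cusp form, and any $\delta < 3-2\sqrt2 = 0.1715\ldots$ if $\phi$ is orthogonal to all cusp forms.
\end{theorem}

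This contains \cite[Theorem 3]{Ma}, where the two exponents are $1/30$ and $2/15$. The small numerical gain comes only from optimising the last step. The unconditional exponent $\delta(F)$ is very small.

Theorem \ref{main} is deduced from three results. The first bounds the multiplicity of a Hecke eigenvalue independently of the weight and of the eigenvalue.

\begin{theorem}
\label{mult}
{\rm (a)} If $p$ is as in theorem \ref{main}, every joint eigenspace of the $T_\p$, $\p \mid p$, on $\Ss_k$ has dimension $\ll p^n$.

{\rm (b)} If $\p \nmid \Nn$ is any prime with $F_\p = \Q_p$, every eigenspace of $T_\p$ on $\Ss_k$ has dimension $\ll pQ/\|k\|$.
\end{theorem}

Using (b) in place of (a) gives $\mu_f(\phi^\circ) \ll p(Q/\|k\|)(\log\|k\|)^{-\delta}$ for eigenforms of the single operator $T_\p$. Hence one operator suffices over any field if only one component of the weight grows, at a real place.

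The other two results concern a pair of cuspidal representations $\pi$ and $\pi'$, which may be equal, and unit vectors $\varphi \in \pi \cap \Ss_k$ and $\varphi' \in \pi' \cap \Ss_k$. Write $x_+ = \max(x,0)$.

\begin{theorem}
\label{sievethm}
Define $\beta \ge 0$ by $\LL^{\beta^2} = \max(1, \LL\, L(1,\sym^2\pi))$, define $\beta'$ in the same way for $\pi'$, and put
\[
\Delta = \LL^{-\left((1-\beta)_+^2 + (1-\beta')_+^2\right)/2}.
\]
Then $\langle \phi^\circ\varphi,\varphi'\rangle \ll \LL^\epsilon\Delta^{1/12}$. In the Ramanujan case, $\langle \phi^\circ\varphi,\varphi'\rangle \ll \LL^\epsilon\Delta^{1/2}$.
\end{theorem}

\begin{theorem}
\label{Lthm}
There is $\eta = \eta(F) \in (0,1)$ such that
\[
\langle \phi^\circ\varphi,\varphi'\rangle \ll \LL^{-\eta}\big(L(1,\sym^2\pi)L(1,\sym^2\pi')\big)^{-1/2}.
\]
In the Ramanujan case we may take any $\eta < 1/2$ if $\phi$ is a Hecke-Maass cusp form, and any $\eta < 1$ if $\phi$ is orthogonal to all cusp forms.
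\end{theorem}

\section{Outline of the Proof}
\label{outline}

\subsection{Multiplicities}

Over $\Q$, the trace formula bounds the multiplicity of an eigenvalue of $T_p$ by $O(k/\log k)$ \cite{MS}, which is far too weak for us. For the eigenvalue $0$, Sardari \cite{Sa} and Calegari and Sardari \cite{CS} obtained bounds independent of $k$ from Galois deformation theory. The finiteness of global deformation rings over local ones, which underlies \cite{CS}, also suggests theorem \ref{mult} when $F = \Q$. Over a general field no Galois representations are available, so we argue topologically.

A weight and a system of eigenvalues above $p$ determine a locally algebraic representation $\Pi$ of $GL_2(\Q_p)^n$. The eigenspace embeds in the dual of the homology of a $p$-arithmetic group with coefficients in $\Pi$. The $p$-adic Langlands correspondence provides a lattice in $\Pi$ whose reduction has length at most $4^n$, however large the weight, and each irreducible constituent has homology of dimension $O(p^n)$. The idea of counting cohomological forms by $p$-adic methods goes back to \cite{CE, Ma2}, and Hu \cite{Hu} used mod $p$ representations of $GL_2(\Q_p)$ for this purpose.

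\subsection{Pairs of Eigenforms}

By theorem \ref{mult}, an eigenform at $p$ is a sum of boundedly many Hecke eigenforms. We must therefore estimate the cross terms as well as the diagonal ones. For holomorphic forms over $\Q$ this was done by Constantinescu \cite{Co}, Huang \cite{Hg} and Wattanawanichkul \cite{Wa}. Like them we follow \cite{HS}, using a sieve when the symmetric square $L$-values are small and weak subconvexity when they are not.

Without the Ramanujan bound, weak subconvexity is supplied by Soundararajan and Thorner \cite{ST}. Their theorem has recently been combined with bounds for shifted sums to give effective equidistribution for Maass forms on the modular surface \cite{E1,E2}, and our argument has the same shape. On the sieve side, we use a sixth moment of the Hecke eigenvalues to discard the integers at which they are too large. We treat the zero shift by bounding the mass in the cusp, in the spirit of \cite{So2}. No uniformity in the weights is needed, because multiplication by a unit makes any box round.

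\section{Multiplicities of Hecke Eigenvalues}
\label{padic}

\subsection{Lattices in Locally Algebraic Representations}

Let $\GG = GL_2(\Q_p)/p^\Z$. Let $J_0 = GL_2(\Z_p)$, and let $J_1$ be the subgroup generated by the Iwahori subgroup $I$ and $t = \left(\begin{smallmatrix} 0&1\\p&0\end{smallmatrix}\right)$. These are the stabilisers of a vertex and an edge of the tree. We write $\ind$ for compact induction to $\GG$. A \emph{short presentation} of a representation $\Theta$ is an exact sequence
\[
0 \to \ind_J M \to \ind_{J'} M' \to \Theta \to 0,
\]
where $J, J' \in \{J_0,J_1\}$ and $M, M'$ are free of finite rank over the coefficient ring.

\begin{lemma}
\label{modp}
Every irreducible smooth representation of $\GG$ over $\Fpb$ with a central character has a short presentation in which the modules for $J_0$ have dimension at most $p$, and those for $J_1$ have dimension $1$.
\end{lemma}

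\begin{proof}
We use the classification of Barthel and Livn\'e \cite{BaL} and Breuil \cite{Br}. Up to a twist, such a representation is trivial, or Steinberg, or the cokernel of an injective endomorphism of a representation induced from $\Sym^r\Fpb^2$ with $r \le p-1$. The first two are $H_0$ and $H^1_c$ of the tree, so they are presented by its complexes of chains and of finitely supported cochains.
\end{proof}

Let $E \subset \overline\Q_p$ be a finite extension of $\Q_p$ containing $p^{1/2}$, with integers $\OO_E$ and uniformiser $\varpi$. We enlarge it when convenient. For $m \ge 0$ and $\lambda \in E$ with $\lambda \ne \pm(p^{1/2}+p^{-1/2})$, put
\[
\sigma_\lambda = (\ind_{J_0} 1)/(T_p - \lambda), \qquad V_m = \Sym^m E^2 \otimes |\det|^{m/2}, \qquad \Pi_{m,\lambda} = \sigma_\lambda\otimes V_m.
\]
Here $\sigma_\lambda$ is the irreducible unramified principal series with Satake parameters $\alpha^{\pm1}$, where $\lambda = \alpha+\alpha^{-1}$. The representation $\Pi_{m,\lambda}$ is also irreducible.

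\begin{prop}
\label{lattice}
Suppose that $a = p^{(m+1)/2}\lambda$ lies in $\OO_E$. Then there is a torsion free $\OO_E[\GG]$-module $\Theta$ with a short presentation, such that $\Theta[1/p] = \Pi_{m,\lambda}$ and $\Theta\otimes\Fpb$ has length at most $4$.
\end{prop}

\begin{proof}
Write $\Pi = \Pi_{m,\lambda}$. Let $K_1 \subset J_0$ be the principal congruence subgroup of level $p$, and put $D_0 = \sigma_\lambda^{K_1}\otimes V_m$ and $D_1 = \sigma_\lambda^I\otimes V_m$. The resolution of Schneider and Stuhler \cite{SS} gives an exact sequence
\[
0 \to \ind_{J_1}(D_1\otimes{\rm sgn}) \to \ind_{J_0}D_0 \to \Pi \to 0,
\]
where ${\rm sgn}$ is the orientation character. Following Vign\'eras \cite{Vi}, we consider $J_0$-stable lattices $M_0 \subset D_0$ for which $M_1 = M_0\cap D_1$ is stable under $t$, and call them \emph{good}. Given a good lattice, let $\Theta$ be the cokernel of $\ind_{J_1}(M_1\otimes{\rm sgn}) \to \ind_{J_0}M_0$. Since $M_1/\varpi$ injects into $M_0/\varpi$, we see by looking at an extremal vertex of the support of a chain that this map is injective modulo $\varpi$. Hence $\Theta$ is torsion free, has a short presentation, and satisfies $\Theta[1/p] = \Pi$. As $\Theta$ is finitely generated over $\OO_E[\GG]$, its $\varpi$-adic completion is a unit ball in the universal unitary completion $\widehat\Pi$ of $\Pi$. If $\widehat\Pi \ne 0$, then $\Pi$ has an invariant norm, whose unit ball meets $D_0$ in a good lattice.

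Suppose first that $\lambda \ne \pm2$. If $a$ is a unit, then $\widehat\Pi$ is the continuous parabolic induction of a unitary character \cite[Proposition 2.2.1]{BE}, and its reduction has length at most $2$. If $a$ is not a unit, then $\widehat\Pi$ is, up to a unitary twist, the Banach space attached to the irreducible crystalline representation with Frobenius polynomial $x^2 - ax + p^{m+1}$. This polynomial has distinct roots, so the main theorem of Berger and Breuil \cite{BB} says that $\widehat\Pi$ is nonzero, admissible and absolutely irreducible. By \cite[Theorem 1.4]{CDP}, the reduction of any such representation has length at most $4$ over $\Fpb$.

It remains to treat $\lambda = 2\alpha_0$ with $\alpha_0 = \pm1$. We deform the parameter, as Pa\v{s}k\=unas \cite{Pa} does for odd $p$. Realise the principal series $\sigma_{\alpha+\alpha^{-1}}$ on $\mathbb P^1(\Q_p)$. Then $D_0$, $D_1$ and the action of $J_0$ are independent of $\alpha$, and $t$ acts on $D_1$ by an operator $t_\alpha$ which is continuous in $\alpha$. We have $D_0 = V_m\oplus({\rm St}\otimes V_m)$, where ${\rm St}$ is the Steinberg representation of $GL_2(\mathbb F_p)$. The two summands are absolutely irreducible and inequivalent under $J_0$. The natural projection $P : D_0 \to D_1$ preserves both of them, so $p^cP$ lies in the image of $\OO_E[J_0]$ for some $c$.

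Let $R_\alpha \subset \End(D_0)$ be the $\OO_E$-algebra generated by $J_0$ and $p^ct_\alpha P$. It preserves every lattice which is good for $\alpha$. Because $\sigma_\lambda^I$ is irreducible under the Iwahori-Hecke algebra, $t_{\alpha_0}P$ preserves neither summand of $D_0$. By Burnside's theorem, finitely many words in the generators of $R_{\alpha_0}$ therefore form a basis of $\End(D_0)$. For $\alpha$ near $\alpha_0$ the corresponding words span the same lattice, so all these $R_\alpha$ contain a fixed neighbourhood of $0$. We may thus choose $\alpha \ne \alpha_0$ so close to $\alpha_0$ that $(t_\alpha - t_{\alpha_0})P \in pR_\alpha$ and the previous case applies to $\alpha$. If $M_0$ is good for $\alpha$, then
\[
(t_\alpha - t_{\alpha_0})M_1 \subset pM_0\cap D_1 = pM_1.
\]
Hence $M_0$ is also good for $\alpha_0$, and the two modules $\Theta$ have the same reduction.
\end{proof}

\subsection{Homology of $p$-Arithmetic Groups}

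Let $\Sigma$ be the set of primes in either part of theorem \ref{mult}. Fix a nonzero eigenspace $\mathcal E \subset \Ss_k$, with eigenvalues $(\lambda_\p)_{\p\in\Sigma}$. For an embedding $\tau : F \to \C$ above $v$, put $m_\tau = k_v-2$ if $v$ is real and $m_\tau = k_v/2-1$ if $v$ is complex. Let $V = \otimes_\tau\Sym^{m_\tau}\C^2$, a representation of $SL_2(F)$.

Fix an isomorphism $\C \simeq \overline\Q_p$. Each $\p \in \Sigma$ is then induced by exactly one embedding, whose exponent we denote by $m_\p$. In part (b) we choose the isomorphism so that this embedding has weight $\|k\|$. Take $E$ to contain the $\lambda_\p$ and all conjugates of $F$. By (\ref{theta}), $\lambda_\p \neq \pm(p^{1/2}+p^{-1/2})$.

Choose $\ell \in \{3,5\}$ different from $p$, and let $\widetilde K \subset SL_2(\widehat\OO)$ be the principal congruence subgroup of level $\ell\Nn$. The groups
\begin{equation}
\label{arith}
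SL_2(F)\cap g\widetilde Kg^{-1}, \qquad g \in G(\A_{\rm fin}),
\end{equation}
are torsion free and fall into finitely many isomorphism classes. By \cite{BS}, they have classifying spaces with $O(1)$ cells. For $g \in G(\A_{\rm fin})$ with trivial components at $\Sigma$, let $\Lambda = \Lambda_g$ be the group of elements of $SL_2(F)$ which lie in $g\widetilde Kg^{-1}$ at all finite places outside $\Sigma$.

The tensor product of the factors of $V$ which do not belong to $\Sigma$ has a $\Lambda$-stable $\OO_E$-lattice $V'$. Its rank is $1$ in part (a), and at most $Q/\|k\|$ in part (b). Put $\sigma = \otimes_{\p\in\Sigma}\sigma_{\lambda_\p}$. As a representation of $\Lambda$, the space $\sigma\otimes V$ is obtained from $(\otimes_\p\Pi_{m_\p,\lambda_\p})\otimes V'$ by extending scalars.

Let $J \subset \GG^\Sigma$ be a product of copies of $J_0$ and of $i$ copies of $J_1$. By strong approximation $\Lambda$ is dense in $SL_2(\Q_p)^\Sigma$, so it has at most $2^n$ orbits on $\GG^\Sigma/J$. Each stabiliser has index at most $(p+1)^i$ in a group of the form (\ref{arith}). By Shapiro's lemma, if $M$ is a $J$-module which is free of finite rank over $\OO_E$ or $\Fpb$, then
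\begin{equation}
\label{shapiro}
H_*(\Lambda, (\ind_J M)\otimes V') \text{ is generated by } O(p^i\rk M\rk V') \text{ elements.}
\end{equation}

\begin{lemma}
\label{homology}
If $p^{(m_\p+1)/2}\lambda_\p \in \OO_E$ for all $\p\in\Sigma$, then $\dim H_*(\Lambda,\sigma\otimes V) \ll p^{|\Sigma|}\rk V'$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the tensor product of $V'$ and the modules given by proposition \ref{lattice}. All the terms of their short presentations are flat over $\OO_E$, so the tensor product of these presentations is a finite resolution of $\Theta$ by sums of modules as in (\ref{shapiro}). Hence $H_*(\Lambda,\Theta)$ is finitely generated. By the universal coefficient theorem, its rank is at most $\dim H_*(\Lambda,\Theta\otimes\Fpb)$. Now $\Theta\otimes\Fpb$ has a filtration with at most $4^n$ graded pieces, each of which is a tensor product of $V'$ with irreducible representations of the factors of $\GG^\Sigma$. By lemma \ref{modp} and (\ref{shapiro}), each piece has homology of dimension $\ll p^{|\Sigma|}\rk V'$.
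\end{proof}

\subsection{Proof of Theorem \ref{mult}}

Put $q = r_1+r_2$. The Eichler-Shimura construction \cite{BW} attaches a closed $V^*$-valued $q$-form on $\HH_F$ to each cusp form of weight $k$ on an arithmetic quotient $\Gamma\backslash G_\infty^0$, compatibly with translation by $SL_2(F)$. By Borel's theorem on cuspidal cohomology \cite{Bo}, the resulting map to $H^q(\Gamma,V^*)$ is injective.

For $f \in \mathcal E$, let $w \mapsto f_w$ be the $\GG^\Sigma$-equivariant map $\sigma \to L^2(X)$ which sends the spherical vector to $f$. Let $\omega_{f,w}$ be the form attached to the function $x \mapsto f_w(xg)$ on $G_\infty^0$. Then $\gamma\cdot\omega_{f,w} = \omega_{f,\gamma w}$ for $\gamma \in \Lambda$. Fix $o \in \HH_F$. Integration over geodesic simplices gives a homogeneous cocycle
\[
c_f(\gamma_0,\ldots,\gamma_q)(w\otimes v) = \int_{[\gamma_0o,\ldots,\gamma_qo]}\langle\omega_{f,w},v\rangle,
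\]
and so a class $[c_f]$ in $H^q(\Lambda,(\sigma\otimes V)^*) = H_q(\Lambda,\sigma\otimes V)^*$.

Let $\mathcal I = \otimes_\p\ind_{J_0}1$, which surjects onto $\sigma$, and consider the pullback of $[c_f]$ to $H_q(\Lambda,\mathcal I\otimes V)^*$. If we restrict it to an arithmetic subgroup of $\Lambda$ which fixes a lift of $w$, and evaluate at that lift, we obtain the class of $\omega_{f,w}$. The pullback therefore vanishes only if $f$ vanishes on $G_\infty^0G(F_\Sigma)g$. As $X/K$ is covered by $O(1)$ such sets, we obtain an injection
\[
\mathcal E \hookrightarrow \bigoplus_g H_q(\Lambda_g,\sigma\otimes V)^*
\]
with $O(1)$ summands, which remains injective after pulling back to $\mathcal I\otimes V$.

It only remains to check the hypothesis of lemma \ref{homology}. We have just seen that $p^{(m_\p+1)/2}\lambda_\p$ is an eigenvalue of $p^{(m_\p+1)/2}T_\p$ on some $H_q(\Lambda_g,\mathcal I\otimes V)$. This operator preserves the lattice $\ind_{J_0}\Sym^{m_\p}\OO_E^2$ in $(\ind_{J_0}1)\otimes V_{m_\p}$. By (\ref{shapiro}) it therefore preserves a finitely generated lattice in the homology, and its eigenvalues are integral. This proves theorem \ref{mult}. \qed

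\section{Sieving without the Ramanujan Bound}
\label{sieve}

In this section we prove theorem \ref{sievethm}. Fix a finite set $S$ of places, containing the infinite places, the primes dividing $2\Nn$ and the ramified primes, such that $\OO_S$ is a principal ideal domain. From now on ideals are those of $\OO_S$, and $N\xi = |\xi|_S$. Write $\lambda = \lambda_\pi$ and $L = L^S(1,\sym^2\pi) \asymp L(1,\sym^2\pi)$. Objects attached to $\pi'$ carry a prime.

Since $\dim\pi_{\rm fin}^K \ll 1$, we may assume in theorems \ref{sievethm} and \ref{Lthm} that $\varphi$ and $\varphi'$ are pure tensors. For $x \in F_S$, $y \in F_S^\times$ and $\kappa \in \KK_S$, the Fourier expansion of $\varphi$ is
\begin{equation}
\label{fourier}
\varphi(u(x)a(y)\kappa) = L^{-1/2}\sum_{0\ne\xi\in\OO_S}\frac{\lambda(\xi)}{N\xi^{1/2}}W(a(\xi y)\kappa)\psi(\xi x),
\end{equation}
where $\psi$ is the standard additive character. By the Rankin-Selberg formula for $\|\varphi\|$, the integral of $|W(a(y)\kappa)|^2$ over $F_S^\times\times\KK_S$ is a positive constant depending only on $F$ and $S$. We show in section \ref{appW} that
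\begin{equation}
\label{moment}
\int_{\KK_S}\int_{F_S^\times}|W(a(y)\kappa)|^2\prod_{v\in S}\max\left(\frac{|y|_v}{Q_v},\frac{Q_v}{|y|_v}\right)^{3/4}d^\times y\,d\kappa \ll 1.
\end{equation}
This is all that we shall need to know about $W$.

\subsection{Sums of Hecke Eigenvalues}

Let $\Pi$ be a unitary cuspidal representation of $GL_d/F$, $d \le 4$, unramified outside $S$. Let $C(\Pi) \ge 3$ be its analytic conductor, and write $a_\Pi(\n)\Lambda(\n)$ for the coefficients of $-L'/L(s,\Pi)$, where $\Lambda$ is now the von Mangoldt function. The Hadamard factorisation of $L(s,\Pi\times\widetilde\Pi)$ gives, as in \cite[Lemma 2.3]{ST},
\begin{equation}
\label{RS}
\sum_\n\frac{|a_\Pi(\n)|^2\Lambda(\n)}{N\n^s} \le \frac1{s-1} + O(\log C(\Pi)), \qquad s>1.
\end{equation}
Put $s_0 = 1+1/\LL$. Applying (\ref{RS}) to the cuspidal constituents of $\sym^3\pi$, which is automorphic by \cite{KS}, we obtain
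\begin{equation}
\label{sixth}
\sum_\p(1+|\lambda(\p)|)^6\frac{\log N\p}{N\p^{s_0}} \ll \LL.
\end{equation}

The function $L(s,\sym^2\pi)$ has no zero within $c/\LL$ of $s = 1$. This follows from the standard zero-free region \cite{HT} and the absence of Siegel zeros for cusp forms on $GL_2$ and $GL_3$ \cite{HL,HR,Ba}. If $\pi$ is dihedral there are also quadratic characters to consider, but these lie in a fixed finite set. It follows that ${\rm Re}\,(s-\rho)^{-1} \ll {\rm Re}\,(s_0-\rho)^{-1}$ for $1 \le s \le s_0$ and every nontrivial zero $\rho$. The sum of the right side over $\rho$ is $O(\LL)$, because $\zeta_F(s)L(s,\sym^2\pi)$ is decreasing for $s>1$. Hence the logarithmic derivative of $L(s,\sym^2\pi)$ is $O(\LL)$ on $[1,s_0]$, and
\begin{equation}
\label{Z}
1 \le Z := \sum_\n\frac{\lambda(\n)^2}{N\n^{s_0}} \le \zeta_F^S(s_0)L^S(s_0,\sym^2\pi) \ll \LL L.
\end{equation}

Let $\nu$ be the probability measure $\nu(\n) = Z^{-1}\lambda(\n)^2N\n^{-s_0}$ on ideals, and write $\mathbb E$ for expectation with respect to it. The exponents of distinct primes in $\n$ are independent under $\nu$, and $\nu(\p^j\,\|\,\n) \le \lambda(\p^j)^2N\p^{-js_0}$.

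\begin{lemma}
\label{escape}
Put $M(x) = \sum_{N\n\le x}\lambda(\n)^2$. For $x > 0$ and $T \ge 1$ we have
\begin{align}
\label{M}
M(x) &\ll \LL^\epsilon Lx(1+Q/x)^{1/2+\theta+\epsilon}, \\
\label{cusp}
\int_X|E_T-1||\varphi|^2 &\ll \LL^\epsilon T^{-1/2+\theta+\epsilon}.
\end{align}
\end{lemma}

\begin{proof}
For any $T > 0$, let $\mathcal N_T(g)$ be the number of $\gamma \in B(F)\backslash G(F)$ with $H(\gamma g) \ge 1/T$. Unfolding gives
\begin{equation}
\label{unfoldM}
\int_X\mathcal N_T|\varphi|^2 = \frac cL\int_{\KK_S}\int_{F_S^\times}|W(a(y)\kappa)|^2\frac{M(T|y|)}{|y|}d^\times y\,d\kappa
\end{equation}
for a constant $c>0$. If $T \ge 1$, summing (\ref{ET}) dyadically shows that $\mathcal N_T \ll T$. By (\ref{moment}), at least half of the mass of $|W|^2$ lies in a range $|y| \asymp Q$. Hence $M(x) \ll Lx$ for $x \ge Q$.

Now let $x = Q/P^2$ with $P > 1$. Since $M(x) \le M(Q)$, we may assume that $P \ge \LL^\epsilon$. Let $\mathcal P$ be the set of primes with $P/2 < N\p \le P$, let $w(\n)$ be the number of them which divide $\n$, and put $r = P^{2\theta+\epsilon}$. By (\ref{theta}),
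\[
\nu(w > r) \le e^{-r}\,\mathbb E\,e^w \le \exp(-r+O(P^{2\theta})) \ll \LL^{-1}.
\]
By (\ref{Z}), the ideals with $w(\n) > r$ therefore contribute $O(Lx)$ to $M(x)$.

As $\lambda(\p^2) = \lambda(\p)^2-1$, for each $\p\in\mathcal P$ we may choose $j(\p)\in\{1,2\}$ with $|\lambda(\p^{j(\p)})| \ge 1/2$. If $N\n \le x$ and $w(\n) \le r$, then at least half of the primes in $\mathcal P$ do not divide $\n$, and for each of these $\n\p^{j(\p)}$ has norm at most $Q$. No ideal arises in more than $r+1$ such ways. The remaining contribution to $M(x)$ is thus $\ll r|\mathcal P|^{-1}M(Q) \ll LxP^{1+2\theta+2\epsilon}$, which proves (\ref{M}).

Finally, take $T = 1/A$ with $A \ge 1$ in (\ref{unfoldM}). By (\ref{M}) and (\ref{moment}), the mass of $|\varphi|^2$ on the set $\hgt \ge A$ is $\ll \LL^\epsilon A^{-1/2+\theta+\epsilon}$. Together with (\ref{ET}) this gives (\ref{cusp}).
\end{proof}

\subsection{Shifted Convolution Sums}

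A \emph{box} of size $x = \prod x_v$ is a set
\[
\mathcal B = \{\xi\in\OO_S : x_v \le |\xi|_v < 2x_v \text{ for all } v\in S\}.
\]
Its elements satisfy $N\xi \asymp x$, and each ideal has $O(1)$ generators in it. Put
\[
m(\n) = \frac{\lambda(\n)^2}{L\,N\n}.
\]
Let $D = \Delta$ in the Ramanujan case and $D = \Delta^{1/4}$ otherwise, so that $\LL^{-1} \le D \le 1$.

\begin{prop}
\label{shifted}
There are sets of ideals $\mathcal G$ and $\mathcal G'$ with the following properties. If $\mathcal B$ and $\mathcal B'$ are boxes with sizes in $[Q^{1/2},Q^2]$, and $0 \ne h \in \OO_S$, then
\begin{gather}
\label{bad}
\sum_{\xi\in\mathcal B,\ (\xi)\notin\mathcal G}m(\xi) + \sum_{\xi\in\mathcal B',\ (\xi)\notin\mathcal G'}m'(\xi) \ll \LL^\epsilon D^2, \\
\label{good}
\sum_{\substack{\xi\in\mathcal B,\ \xi+h\in\mathcal B' \\ (\xi)\in\mathcal G,\ (\xi+h)\in\mathcal G'}}\sqrt{m(\xi)m'(\xi+h)} \ll \LL^\epsilon Nh^{\theta+\epsilon}D.
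\end{gather}
\end{prop}

\begin{proof}
Put $R = \log\LL/\sqrt{\log\log\LL}$ and $z = Q^{1/R}$, so that $e^{O(R)} \ll \LL^\epsilon$. Factor each ideal as $\n = \Aa\Bb$, where the primes dividing $\Aa$ have norm at most $z$ and those dividing $\Bb$ have norm greater than $z$. We also write $\nu$ for the distributions of $\Aa$ and of $\Bb$, which are independent. Define
\[
A(\Aa) = 1 + \LL\,\nu\{\Aa_1 : \lfloor\log N\Aa_1\rfloor = \lfloor\log N\Aa\rfloor\}, \qquad U = \Delta^{-1/2}.
\]
Let $\mathcal G$ be the set of ideals for which
\begin{equation}
\label{G}
N\Aa \le Q^{1/10} \qquad\text{and}\qquad \lambda(\Bb)^4 \le UA(\Aa),
\end{equation}
the second condition being omitted in the Ramanujan case. Define $\mathcal G'$ in the same way.

\medskip\noindent
\emph{The exceptional ideals.} By (\ref{Z}) we have $m(\n) \ll \LL\nu(\n)$ for $N\n \le Q^3$. H\"older's inequality and (\ref{sixth}) give
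\[
\sum_{N\p\le z}\lambda(\p)^2\frac{\log N\p}{N\p^{s_0}} \ll \LL^{1/3}(\log z)^{2/3} = R^{1/3}\log z.
\]
Put $\alpha = \log R/(4\log z)$. We have $N\p^\alpha - 1 \le \alpha R^{1/4}\log N\p$ for $N\p\le z$, and higher prime powers contribute $O(1)$ because $\theta<1/4$. Hence $\log\mathbb E\,N\Aa^\alpha \ll R^{7/12}\log R$, and
\[
\nu(N\Aa > Q^{1/10}) \le \exp\left(-\tfrac1{40}R\log R + o(R)\right) \ll \LL^{-3}.
\]
The ideals which fail the first condition in (\ref{G}) thus contribute $O(\LL^{-2})$ to (\ref{bad}).

For the second condition, the Hecke recursion gives $|\lambda(\p^j)| \le (1+|\lambda(\p)|)^j$. Since $6\theta<1$, it follows from (\ref{sixth}) that
\[
\mathbb E\,\lambda(\Bb)^4 \le \prod_{N\p>z}\left(1+\frac{2(1+|\lambda(\p)|)^6}{N\p^{s_0}}\right) \le e^{O(R)}.
\]
The definition of $A$ gives $\sum_{N\Aa\asymp y}\nu(\Aa)/A(\Aa) \ll \LL^{-1}$ for every $y$. If $\mathcal B$ has size $x$, the ideals which fail the second condition therefore contribute
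\[
\ll \frac\LL U\sum_\Bb\nu(\Bb)\lambda(\Bb)^4\sum_{N\Aa\asymp x/N\Bb}\frac{\nu(\Aa)}{A(\Aa)} \ll \frac{\LL^\epsilon}U = \LL^\epsilon D^2.
\]
This proves (\ref{bad}).

\medskip\noindent
\emph{The sieve.} Suppose that $N\mathfrak q \le x$. The number of $\xi\in\OO_S$ which lie in a given class modulo $\mathfrak q$ and satisfy $|\xi|_v \le 2x_v$ for all $v\in S$ is
\[
x^*/N\mathfrak q + O\big((x/N\mathfrak q)^{1-1/n}\big),
\]
where $x^*\asymp x$ depends only on the box. Indeed, by the $S$-unit theorem we may divide by a generator of $\mathfrak q$ so that the sides at the finite places become $\asymp 1$ and those at the infinite places become comparable. We are then counting points of a translate of one of finitely many lattices in a round region.

Fix the parts $\Aa$ of $(\xi)$ and $\Aa'$ of $(\xi+h)$, both of norm at most $Q^{1/10}$. Their greatest common divisor $\Dd$ divides $h$, and $\xi$ lies in one class modulo $\Aa\Aa'/\Dd$. Moreover $\xi$ avoids two classes modulo each prime $\p\nmid\Aa\Aa'h$ with $N\p\le z$. We apply Selberg's sieve of level $z^2$ in the smaller of the two boxes. The error terms are negligible as $z = Q^{o(1)}$. If the boxes have sizes $x$ and $x'$, we find that the number of $\xi$ is
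\[
\ll \frac{\min(x,x')N\Dd}{N\Aa N\Aa'}\prod_{\substack{N\p\le z\\ \p\nmid\Aa\Aa'h}}\left(1-\frac2{N\p}\right) \ll \LL^{-2+\epsilon}Nh^\epsilon\frac{\sqrt{xx'}\,N\Dd}{N\Aa N\Aa'}.
\]

Let $\nu_0$ be the probability measure on the ideals $\Aa$ which is proportional to $N\Aa^{-s_0}$. Its normalising constant is $\asymp\log z$. By (\ref{Z}), for $N\Aa\le Q$ we have
\[
\frac{|\lambda(\Aa)|}{\LL L^{1/2}N\Aa} \ll \sqrt{\nu(\Aa)\nu_0(\Aa)}.
\]
Outside the Ramanujan case, the left side of (\ref{good}) is therefore
\begin{equation}
\label{PP}
\ll \LL^\epsilon Nh^\epsilon U^{1/2}\sum_{\Dd\mid h}N\Dd\,P_\Dd P'_\Dd, \qquad P_\Dd = \sum_{\Dd\mid\Aa}\sqrt{\nu(\Aa)\nu_0(\Aa)}\,A(\Aa)^{1/4}.
\end{equation}
In the Ramanujan case $|\lambda(\Bb)| \le 2^{3R} \ll \LL^\epsilon$, so (\ref{PP}) holds with $U$ and $A$ replaced by $1$.

\medskip\noindent
\emph{The Euler product.} Put $\mathcal H = \sum_\Aa\sqrt{\nu(\Aa)\nu_0(\Aa)}$. Expanding as a product over primes and using $\theta<1/4$, we obtain
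\[
\log\mathcal H = -\frac12\sum_{N\p\le z}\frac{(|\lambda(\p)|-1)^2}{N\p^{s_0}} + O(1).
\]
In the same way (\ref{Z}) gives $\sum_{N\p\le z}\lambda(\p)^2N\p^{-s_0} \le \beta^2\log\LL + O(1)$, while $\sum_{N\p\le z}N\p^{-s_0} \sim \log\LL$. The triangle inequality in $\ell^2$ now shows that $\mathcal H \ll \LL^{-(1-\beta)_+^2/2+\epsilon}$. Hence $\mathcal H\mathcal H' \ll \LL^\epsilon\Delta$. By (\ref{theta}) and multiplicativity we also have
\[
\sum_{\Dd\mid\Aa}\sqrt{\nu(\Aa)\nu_0(\Aa)} \ll N\Dd^{-1+\theta+\epsilon}\mathcal H,
\]
which gives (\ref{good}) in the Ramanujan case.

In general, each value of $\lfloor\log N\Aa\rfloor$ has $\nu_0$-probability $O(1/\log z)$. It follows that $\sum\nu_0(\Aa)A(\Aa) \ll R$, and so $\sum\sqrt{\nu(\Aa)\nu_0(\Aa)A(\Aa)} \ll R^{1/2}$. By Cauchy-Schwarz,
\[
P_\Dd \ll \LL^\epsilon\big(N\Dd^{-1+\theta+\epsilon}\mathcal H\big)^{1/2}.
\]
Thus (\ref{PP}) is $\ll \LL^\epsilon Nh^{\theta+\epsilon}(U\Delta)^{1/2}$, which is (\ref{good}).
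\end{proof}

\subsection{Unfolding}

Put $T = 1/D$, so that $1 \le T \le \LL$. As $\phi^\circ$ is bounded, (\ref{cusp}) gives
\begin{equation}
\label{insert}
\langle\phi^\circ\varphi,\varphi'\rangle = \int_XE_T\,\phi^\circ\varphi\overline{\varphi'} + O(\LL^\epsilon T^{-1/2+\theta}).
\end{equation}
After unfolding $E_T$, the integral becomes a constant multiple of
\[
\int_{\OO_S^\times\backslash F_S^\times}\int_{\KK_S}\int_{\OO_S\backslash F_S}(\phi^\circ\varphi\overline{\varphi'})(u(x)a(y)\kappa)\frac{\omega(T|y|)}{T|y|}dx\,d\kappa\,d^\times y.
\]
Let $y_T\in F_S^\times$ equal $T^{-1/n}$ at the infinite places and $1$ elsewhere. We may take $y$ to lie in $y_T\Omega$, where $\Omega$ is a fixed compact set. Write
\[
\phi^\circ(u(x)a(y)\kappa) = \sum_{h\in\OO_S}c_h(y,\kappa)\psi(hx), \qquad c_h = \sup_{y_T\Omega\times\KK_S}|c_h(y,\kappa)|.
\]
The spectral expansion of $\phi^\circ$ converges rapidly and contains only cusp forms and unitary Eisenstein series. Their constant terms are $O(|y|^{1/2})$, so $c_0 \ll T^{-1/2}$. Since $E_T \ll 1$, the term $h=0$ contributes $O(T^{-1/2})$.

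By $K$-invariance, $c_h$ vanishes unless $h$ lies in a fixed fractional ideal of $\OO$. In that case $Nh \ll \|h\|^n$, where $\|h\|$ is the largest conjugate of $h$. The derivatives of $\phi$ are bounded, so Parseval's identity in $x$ and the Sobolev inequality in $(y,\kappa)$ give $\sum_hc_h^2(1+T^{-1/n}\|h\|)^A \ll_A 1$ for every $A$. By Cauchy-Schwarz,
\begin{equation}
\label{ch}
\sum_{h\ne0}c_hNh^{\theta+\epsilon} \ll T^{1/2+\theta+\epsilon}.
\end{equation}

For $j\in\Z^S$, put $|j| = \sum|j_v|$, and let $\mathcal B_j$ be the box $2^{j_v} \le |\xi y_T|_v/Q_v < 2^{j_v+1}$. It has size $QT\prod2^{j_v}$. By (\ref{moment}), the integral of $|W(a(\xi y)\kappa)|^2$ over $y_T\Omega\times\KK_S$ is $\ll 2^{-3|j|/4}$ for $\xi\in\mathcal B_j$. Substituting (\ref{fourier}) and applying Cauchy-Schwarz, we find that the contribution of $h\ne0$ is
\[
\ll c_h\sum_{j,j'}2^{-3(|j|+|j'|)/8}\sum_{\xi\in\mathcal B_j,\ \xi+h\in\mathcal B_{j'}}\sqrt{m(\xi)m'(\xi+h)}.
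\]
As $1/2+\theta<5/8$, the bound (\ref{M}) gives
\begin{equation}
\label{boxmass}
\sum_{\xi\in\mathcal B_j}m(\xi) \ll \LL^\epsilon2^{5|j|/8}.
\end{equation}
The pairs with $\max(|j|,|j'|) > \LL/2$ therefore contribute $O(c_hQ^{-1/100})$. Proposition \ref{shifted} applies to the other pairs. We bound the terms with $(\xi)\notin\mathcal G$ or $(\xi+h)\notin\mathcal G'$ by Cauchy-Schwarz, (\ref{bad}) and (\ref{boxmass}), and the remaining terms by (\ref{good}). The sum over $j$ and $j'$ converges, and the contribution of $h$ is $\ll c_h\LL^\epsilon Nh^{\theta+\epsilon}D$. With (\ref{insert}) and (\ref{ch}), this gives
\[
\langle\phi^\circ\varphi,\varphi'\rangle \ll \LL^\epsilon\big(T^{-1/2+\theta}+T^{1/2+\theta}D\big) \ll \LL^\epsilon D^{1/2-\theta}.
\]
Since $(1/2-7/64)/4 > 1/12$, theorem \ref{sievethm} follows. \qed

\section{Proof of Theorem \ref{Lthm}}
\label{subconvex}

\subsection{Triple Products}

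Expand $\phi^\circ$ in $K_\infty K$-invariant cusp forms and unitary Eisenstein series, all taken to be unit pure tensors. The coefficients decay faster than any power of the analytic conductor. It is therefore enough to treat each term with a polynomial loss in its conductor.

Let $\phi_\sigma$ be such a vector in a cuspidal representation $\sigma$. Ichino's formula \cite{Ic} states that
\[
|\langle\phi_\sigma\varphi,\varphi'\rangle|^2 = c\,\frac{L^S(1/2,\pi\times\pi'\times\sigma)}{LL'\,L^S(1,\sym^2\sigma)}\prod_{v\in S}I_v,
\]
where $c$ depends only on $F$ and $S$, and $I_v$ is the integral over $G(F_v)$ of the product of the diagonal matrix coefficients of the three local unit vectors. We show in section \ref{appI} that $I_v \ll Q_v^{-1}$. Since $L^S(1,\sym^2\sigma) \gg C(\sigma)^{-O(1)}$, we obtain
\begin{equation}
\label{cuspterm}
|\langle\phi_\sigma\varphi,\varphi'\rangle|^2 \ll C(\sigma)^{O(1)}\frac{|L^S(1/2,\pi\times\pi'\times\sigma)|}{QLL'}.
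\end{equation}

Now let $E$ be the Eisenstein series attached to a unit vector $b$ in the representation induced from a unitary Hecke character $\chi$. By Rankin-Selberg unfolding, $\langle E\varphi,\varphi'\rangle$ equals
\[
\frac{c\,L^S(1/2,\pi\times\pi'\times\chi)}{\sqrt{LL'}\,L^S(1,\chi^2)}\int_{\KK_S}\int_{F_S^\times}(W\overline{W'})(a(y)\kappa)\,b(\kappa)\chi(y)|y|^{-1/2}d^\times y\,d\kappa.
\]
As the level is fixed, $b \ll 1$ on $\KK_S$. By (\ref{moment}) the integral converges absolutely and is $O(Q^{-1/2})$. Hence
\begin{equation}
\label{eisterm}
\langle E\varphi,\varphi'\rangle \ll C(\chi)^{O(1)}\frac{|L^S(1/2,\pi\times\pi'\times\chi)|}{\sqrt{QLL'}}.
\end{equation}

\subsection{Weak Subconvexity}

Theorem \ref{Lthm} follows from (\ref{cuspterm}), (\ref{eisterm}) and the next lemma.

\begin{lemma}
Let $\sigma$ be one of the cuspidal representations or characters above, and let $d\in\{1,2\}$ be its degree. There is $\eta_0 = \eta_0(F) > 0$ such that
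\[
L^S(1/2,\pi\times\pi'\times\sigma) \ll C(\sigma)^{O(1)}Q^{d/2}\LL^{-\eta_0}.
\]
In the Ramanujan case we may take any $\eta_0<1$, provided that the implied constant is allowed to depend on $\sigma$ when $d = 2$.
\end{lemma}

\begin{proof}
By Ramakrishnan \cite{Ra}, $\pi\boxtimes\pi'$ is an isobaric sum of unitary cuspidal representations $\Pi_i$. Their finite conductors are bounded. The gamma factor of $\pi\boxtimes\pi'$ is $\Gamma_\C(s+k_v-1)\Gamma_\C(s)$ at a real place and $\Gamma_\C(s+k_v/2)^2\Gamma_\C(s)^2$ at a complex place, so $\prod C(\Pi_i) \asymp Q^2$. The Euler factors at $S$ are harmless because $3\cdot7/64<1/2$. It thus suffices to prove that each $\Pi = \Pi_i$ satisfies
\begin{equation}
\label{weak}
L(1/2,\Pi\times\sigma) \ll C(\sigma)^{O(1)}C(\Pi)^{d/4}(\log C(\Pi))^{-\eta_0}.
\end{equation}
If $C(\Pi) \le C(\sigma)^A$ for a large constant $A$, this follows from convexity, so we assume the contrary. The shifts in the gamma factors of $\Pi$ are real, so a twist $\sigma\otimes|\cdot|^{it}$ isomorphic to $\widetilde\Pi$ would have $t \ll C(\sigma)$, and its conductor would be too small. Hence $L(s,\Pi\times\sigma)$ is entire. Its conductor $C$ is $C(\Pi)^dC(\sigma)^{O(1)}$, so both $C(\Pi)$ and $C(\sigma)$ are at most $C^2$.

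Soundararajan and Thorner \cite[Corollary 1.3]{ST} prove that
\[
L(1/2) \ll_m |L(3/2)|^2\,C^{1/4}(\log C)^{-1/(10^{17}m^3)}
\]
for an entire Euler product of degree $m$ over $\Q$ and conductor $C$ with the usual functional equation. Their hypotheses are that $L(1)\ne0$, that the Ramanujan and Selberg bounds hold with exponent $1-1/m$, and that the coefficients $a(l)\Lambda(l)$ of $-L'/L$ satisfy
\[
\sum_l\frac{|a(l)|\Lambda(l)}{l^s} \le \frac m{s-1}+m\log C+O(m^2), \qquad \sum_{x<l\le xe^{1/T}}|a(l)|\Lambda(l) \ll_m \frac xT
\]
for $s>1$, $T\ge1$ and $x \gg_m (CT)^{144m^3}$.

We apply this to $L(s,\Pi\times\sigma)^r$, viewed as an Euler product over $\Q$, where $r$ is a large integer depending on $F$. Rankin-Selberg $L$-functions do not vanish at $1$. The local bounds hold with exponent $21/64$, which also shows that $L(3/2) \ll 1$ and that the primes in $S$ may be ignored in both sums. At the other primes we have $2|a_{\Pi\times\sigma}| \le |a_\Pi|^2+|a_\sigma|^2$. The first sum is therefore at most $r/(s-1)+O(r\log C)$ by (\ref{RS}). For the second we use the Brun-Titchmarsh inequality
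\[
\sum_{x<N\n\le xe^{1/T}}|a_\Pi(\n)|^2\Lambda(\n) \ll \frac xT \qquad\text{for } x \ge (C(\Pi)T)^{O(1)},
\]
and its analogue for $\sigma$. This is \cite[Theorem 2.4]{ST} over $\Q$, and is proved over number fields in \cite{HT}. Taking the $r$th power multiplies both $m$ and $\log C$ by $r$, so both hypotheses hold once $r$ is large. Taking $r$th roots gives (\ref{weak}).

In the Ramanujan case we have $|a_\Pi| \le 4$ outside $S$. The weak Ramanujan hypothesis $\sum_{x<l\le ex}|a(l)|^2\Lambda(l)/l \ll 1$ then holds for $\Pi\times\sigma$. This is clear, with a uniform constant, if $d=1$, and it follows from Rankin-Selberg theory for the fixed representation $\sigma$ if $d=2$, as in \cite[Section 8.2]{Ma}. Soundararajan's theorem \cite[Theorem 1]{So} now gives (\ref{weak}) for any $\eta_0<1$.
\end{proof}

\section{Conclusion of Proof}
\label{conclusion}

We first show that
\begin{equation}
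\label{pair}
\langle\phi^\circ\varphi,\varphi'\rangle \ll \LL^{-\delta}
\end{equation}
with $\delta$ as in theorem \ref{main}. Define $b \ge 0$ by $b^2 = (\beta^2+\beta'^2)/2$. By (\ref{Z}) we have $L \gg \LL^{\beta^2-1}$, so theorem \ref{Lthm} bounds the left side of (\ref{pair}) by $\LL^{1-b^2-\eta}$. The function $(1-x)_+^2$ is convex and decreasing, and $(\beta+\beta')/2 \le b$, so $\Delta \le \LL^{-(1-b)_+^2}$.

If $b^2 \ge 1-\eta/2$, theorem \ref{Lthm} gives (\ref{pair}) with exponent $\eta/2$. Otherwise $1-b \ge \eta/4$, and theorem \ref{sievethm} gives it with exponent $\eta^2/200$. We may therefore take $\delta = \eta^2/200$.

In the Ramanujan case we obtain any exponent below
\[
\min_{b\ge0}\ \max\big(b^2-1+\eta,\ (1-b)_+^2/2\big).
\]
For $\eta = 1/2$ the minimum is $7/2-2\sqrt3$, attained at $b = \sqrt3-1$. For $\eta=1$ it is $3-2\sqrt2$, attained at $b = \sqrt2-1$. This proves (\ref{pair}).

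Now let $f\in\Ss_k$ be a unit vector. Write $f = \sum_{i=1}^N c_i\varphi_i$, where $c_i \ne 0$ and the $\varphi_i \in \Ss_k$ are unit vectors in distinct cuspidal representations. They lie in $d_p(f)$ joint eigenspaces of the operators above $p$, so $N \ll p^nd_p(f)$ by theorem \ref{mult}. By (\ref{pair}),
\[
\mu_f(\phi^\circ) = \sum_{i,j}c_i\overline{c_j}\langle\phi^\circ\varphi_i,\varphi_j\rangle \ll \LL^{-\delta}\Big(\sum|c_i|\Big)^2 \le N\LL^{-\delta}.
\]
This completes the proof of theorem \ref{main}. \qed

\section{Concentration at a Ramified Prime}
\label{ramified}

We now prove theorem \ref{scar}. The forms are series of the type introduced by Zagier \cite{Za}, weighted by an eigenfunction on the tree which Kamber and Kaufman \cite{KK} used to construct localised eigenvectors of Ramanujan graphs.

Let $\p^2 = (p)$, and let $G_0 = PGL_2/\Q$. Choose an odd prime $\ell$ modulo which $p$ is a quadratic nonresidue, let $\chi$ be the quadratic idele class character of conductor $\ell$, and take $\Nn = (\ell)$. The character $\chi\circ\det$ is trivial on $G_0(\A_{\Q,\rm fin})\cap K$. We may therefore define a function $\Psi$ on $G(\A_{\rm fin})/K$ by
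\[
\Psi(hK) = \chi(\det h) \quad\text{for } h\in G_0(\A_{\Q,\rm fin}),
\]
and $\Psi = 0$ elsewhere. It is a product of local functions, and is left invariant under the group $G_0(\Q)^+$ of elements with positive determinant.

We claim that $T_\p\Psi = 0$. The tree of $G(F_\p)$ is $(p+1)$-regular, and it contains the tree of $G_0(\Q_p)$ with each edge divided in two. The factor of $\Psi$ at $\p$ is supported on the original vertices of this subtree, and alternates in sign on them because $\chi_p(p) = -1$. Every neighbour of such a vertex is the midpoint of an edge, and a midpoint has exactly two neighbours in the support, with opposite signs. This proves the claim.

The elements of $\Ss_{(k,k)}$ are the cuspidal holomorphic differentials $f(z,g)(dz_1dz_2)^{k/2}$ on $(\C\setminus\R)^2\times G(\A_{\rm fin})/K$ which are invariant under $G(F)$. We give them the pointwise norm $|4y_1y_2|^{k/2}|f(z,g)|$. Put
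\[
\omega_k = \Psi(g)(z_1-z_2)^{-k}(dz_1dz_2)^{k/2} \quad\text{if } y_1>0>y_2,
\]
and $\omega_k = 0$ on the other components. This differential is invariant under $G_0(\Q)^+$. On its support it has norm $\cosh(r/2)^{-k}$, where $r$ is the hyperbolic distance from $z_1$ to $\overline{z_2}$. Define
\[
f_k = \sum_{\gamma\in G_0(\Q)^+\backslash G(F)}\gamma^*\omega_k.
\]
Modular curves have finite area, and $\int_0^\infty\cosh(r/2)^{-4}\sinh r\,dr < \infty$. By unfolding, the series converges absolutely in $L^1(Y)$ for $k\ge4$. By holomorphy it also converges absolutely and locally uniformly. Thus $f_k$ is holomorphic and integrable, hence cuspidal, and $T_\p f_k = 0$.

Let $Z\subset Y$ be the image of the set where $r=0$ and $\Psi\ne0$. It is a finite union of totally geodesic surfaces. It is closed, because the convergence for $k=4$ shows that only finitely many translates of these surfaces meet any compact set. On a compact set $C$ disjoint from $Z$, every term has $r\ge r_0$ for some $r_0>0$. Comparing with the series for $k=4$, we see that the norm of $f_k$ is $O(\cosh(r_0/2)^{-k})$ on $C$.

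It remains to bound $\|f_k\|$ from below. Suppose that $\gamma\in G(F)$ maps a subset of positive area of the surface $\{z_2 = \overline{z_1},\ y_1>0\}$ into that surface. Then the two conjugates of $\gamma$ define the same M\"obius transformation, so $\gamma\in G_0(\Q)^+$. Hence there is a point $(z,1)$ at which exactly one term of the series has $r=0$. By dominated convergence, the norm of $f_k$ at this point tends to $1$. The mean value inequality then gives $\|f_k\|^2 \gg k^{-2}$. Therefore $f_k \ne 0$ for large $k$, and
\[
\mu_{f_k}(C) \ll k^2\cosh(r_0/2)^{-2k} \to 0. \qquad \qed
\]

\section{Appendix}
\label{appendix}

We work at a single place $v\in S$, and write $k = k_v$ when $v$ is infinite.

\subsection{Whittaker Functions}
\label{appW}

Normalise the $\KK_v$-average of $|W_v(a(y)\kappa)|^2d^\times y$ to be a probability measure on $F_v^\times$. To prove (\ref{moment}), we must show that the mean of $|y|_v^s$ is $O(Q_v^s)$ for $s=\pm3/4$.

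At a finite place the level is bounded, so the measure is supported on $|y|_v \ll 1$. Its density is $\ll |y|_v^{25/32-\epsilon}$ by \cite{BlB} and \cite[Proposition 3.2.3]{MV}, which is enough. At a real place the measure is proportional to $|y|^ke^{-4\pi|y|}d^\times y$, and the mean is $(4\pi)^{-s}\Gamma(k+s)/\Gamma(k) \ll k^s$.

At a complex place put $|y|_v = r^2$. By Schur orthogonality and the formula of Jacquet and Langlands recalled in \cite[Section 2.4]{Ma}, the measure is proportional to
\[
r^{k+2}\sum_{j=0}^k\binom kjK_{k/2-j}(4\pi r)^2\frac{dr}r.
\]
We use the identities
\begin{gather*}
\int_0^\infty r^wK_\nu(r)^2\frac{dr}r = \frac{2^{w-3}}{\Gamma(w)}\Gamma(w/2)^2\Gamma(w/2+\nu)\Gamma(w/2-\nu), \\
\sum_{j=0}^k\binom kj{\rm B}(j+1+s,k-j+1+s) = {\rm B}(1+s,1+s),
\end{gather*}
where ${\rm B}$ is the beta function. They show that for $s>-1$ the mean of $|y|_v^s$ is
\[
(2\pi)^{-2s}\frac{\Gamma(k/2+1+s)^2}{\Gamma(k/2+1)^2}{\rm B}(1+s,1+s) \ll_s k^{2s}.
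\]

\subsection{Local Triple Products}
\label{appI}

We show that $I_v \ll Q_v^{-1}$. At a finite place each of the three matrix coefficients is $O(\Xi^{25/32-\epsilon})$, where $\Xi$ is the Harish-Chandra function, and $\Xi^{2+\epsilon}$ is integrable. At a real place we bound the coefficient of $\phi_\sigma$ by $1$. What remains is $\int|\langle g\vv_v,\vv_v\rangle|^2dg$, the inverse of the formal degree, which is $O(1/k)$.

At a complex place put $a_t = \operatorname{diag}(e^{t/2},e^{-t/2})$, so that the radial part of Haar measure is $\sinh^2t\,dt$. In the model of $\pi_k$ on $L^2(\C)$, the element $a_t$ acts by $f(z)\mapsto e^tf(e^tz)$. The lowest $\KK_v$-type has an orthonormal basis $f_0,\ldots,f_k$, with $f_j$ proportional to $z^j(1+|z|^2)^{-k/2-1}$. We have $\langle a_tf_i,f_j\rangle = 0$ for $i \ne j$. Put $\rho = \sinh(t/2)$. The substitution $x = |z|^2/(1+|z|^2)$ in $\langle a_{t/2}f_j,a_{-t/2}f_j\rangle$ gives
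\[
m_j(t) := \langle a_tf_j,f_j\rangle = (k+1)\binom kj\int_0^1\frac{x^j(1-x)^{k-j}\,dx}{(1+4x(1-x)\rho^2)^{k/2+1}}.
\]
Hence $0 \le m_j \le 1$, and
\[
\sum_jm_j(t) \le 2(k+1)\int_0^\infty(1+2x\rho^2)^{-k/2-1}dx \le 3\rho^{-2}.
\]
It follows that $\sum_jm_j(t)^2 \le \min(3\rho^{-2},9\rho^{-4}) \ll (\sinh t)^{-2}$. The coefficient of $\phi_\sigma$ is a spherical function, and is $O(e^{-t/2})$ by \cite{BlB}. By Schur orthogonality,
\[
I_v \ll (k+1)^{-2}\int_0^\infty\sum_jm_j(t)^2e^{-t/2}\sinh^2t\,dt \ll k^{-2},
\]
as required.

\end{document}
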